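# Finite-Time Blow-Up for Maxwell–Stefan Diffusion on a Catalytic Surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ideal Maxwell–Stefan system with constant, positive and symmetric friction coefficients, the standard model for the motion of adsorbed species on a densely covered wall. We show that in two space dimensions there is a mixture for which smooth, strictly positive data lead to a discontinuity in finite time. The singularity is discretely self-similar. It occurs in the plane, in every smooth impermeable planar domain and on the wall of a cylindrical pore. Hence the global existence theory for Fickian catalysis models does not extend to Maxwell–Stefan diffusion, even without sorption and reaction.

## Introduction

In heterogeneous catalysis, molecules adsorb on a solid wall, travel along it and react there. Bothe, Köhne, Maier and Saal [7] proved global existence of strong solutions for a model of a single pore in which each species obeys Fick's law; see [1] for Langmuir sorption. They point out that this law omits the cross-effects present at high coverage. These effects are described by the Maxwell–Stefan system

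$$
\partial_tc_i+\operatorname{div}j_i=0,\qquad \nabla c_i=-\sum_{k=0}^Nf_{ik}(c_kj_i-c_ij_k),\qquad \sum_{i=0}^Nc_i=1,\qquad \sum_{i=0}^Nj_i=0. \tag{1}
$$

Here $c_1,\dots,c_N$ are the coverages, $c_0$ is the fraction of vacant sites, and $f_{ik}=f_{ki}>0$ are constants.

System (1) is normally elliptic and locally well-posed [3]. Solutions near equilibrium are global [11, 12]. Weak solutions exist for all data [14], are partially regular [8], and satisfy weak–strong uniqueness [13]. For large data, Bothe recently obtained global strong solutions for ternary mixtures [5] and for additive and affine Darken friction laws [4, 6]. This leaves the question whether smooth solutions of (1) are global for every mixture. We show that they are not, already on a surface.

Singular solutions of general parabolic systems were found by Stará and John [18] in dimensions $d\ge3$ and by Mooney [16] for $d=2$. Their coefficient *functions* are fitted to a prescribed solution, whereas (1) offers only finitely many constants. Dimension two is also special because elliptic systems are regular there, so the mechanism has to be genuinely parabolic.

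The construction has three parts.

1. We first let the friction against the vacancies be a prescribed function of $x$. It represents walls along logarithmic spirals. A mixture moving between such walls has a self-similar singular solution.
2. The walls are then made out of very slow species. These are shaped in a small shrinking core and remain frozen outside it.
3. The forces that shape the slow species are extracted from the singular solution itself by auxiliary species. A degree argument closes this loop.

The rotating profile in Lemma 4.1 follows the spiral ansatz of [16]. Building a self-reproducing machine inside an equation is in the spirit of Tao [19]. We also use laminates [20], the compactness method of [2], and the treatment of time derivatives in two dimensions from [17].

## 1. Main Results

**Theorem 1.1.** (Self-similar blow-up) *There exist $N$, constants $f_{ik}=f_{ki}>0$, a number $\Lambda>1$ and a smooth solution $c$ of (1) on $(\mathbb R^2\times(-\infty,0])\setminus\{(0,0)\}$ such that $\inf c_i>0$ for all $i$,*

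$$c(\Lambda x,\Lambda^2t)=c(x,t),$$

*and $c(\cdot,0)$ is not constant. In particular, $\|\nabla c(t)\|_\infty$ is comparable to $|t|^{-1/2}$, and $c(\cdot,0)$ is discontinuous at the origin.*

**Theorem 1.2.** (Blow-up on bounded surfaces) *Let $\Sigma$ be a smooth bounded planar domain, a flat torus, or the lateral wall of a smooth finite cylinder. For the mixture of Theorem 1.1 there are smooth, strictly positive initial data for which the solution of (1) with no-flux boundary conditions develops an interior discontinuity in finite time.*

**Remark 1.3.** Adding variables on which the solution does not depend gives blow-up in $\mathbb R^d$ and $\mathbb T^d$ for every $d\ge2$, and in impermeable pores $A\times(-h,h)$. The number of species is not explicit, and the coefficients span many orders of magnitude. We make no claim about dimension one or about stability of the singularity.

## 2. Notation

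Let $(r,\theta)$ be polar coordinates, and for $t\le0$ put

$$\rho=(r^2+|t|)^{1/2},\qquad \tau=|t|/\rho^2,\qquad \alpha=\tfrac1{10},\qquad \beta=\tfrac1{100}.$$

The number $\Lambda$ is fixed in Lemma 4.1. A function has *degree* $k$ if $f(\Lambda x,\Lambda^2t)=\Lambda^kf(x,t)$. Concentrations have degree $0$, while fluxes and forces have degree $-1$.

Such functions live on the quotient $M$ of $\{t\le0\}\setminus\{(0,0)\}$ by the scaling. This is a compact manifold with boundary $\{t=0\}$. Norms on $M$ are taken on $\{1\le\rho\le\Lambda^2\}$. Radial functions live on $M_{\rm rad}$, with coordinates $(r^2,t)$. A *static* function has degree $0$ and is independent of $t$; it may be discontinuous at $x=0$.

A group of rotations and reflections acts on $x$ and permutes the species. The dihedral group $D_n$ always contains the *mirror* $\theta\mapsto-\theta$. The Leray projection in $x$ is denoted by $P$.

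### 2.1. Friction systems

We work with systems

$$
\partial_tu_i+\operatorname{div}J_i=0,\qquad \varepsilon_i(\nabla u_i+r_iJ_i)+\sum_jF_{ij}(u_jJ_i-u_iJ_j)=0. \tag{2}
$$

We call $\varepsilon_i>0$ the *weights*, $r_i>0$ the *frictions* and $F_{ij}=F_{ji}\ge0$ the *links*. In Sections 4 and 5 the $r_i$ may be static positive definite tensors. The second equation reads $\mathbf B(u)J+\nabla u=0$, where $S(u)\mathbf B(u)$ is symmetric and positive definite for $S(u)=\operatorname{diag}(\varepsilon_i/u_i)$.

Suppose that the $r_i$ are constants and that (2) holds with

$$F_{ij}\ \text{ replaced by }\ F_{ij}+\delta_0(1-\varepsilon_i\varepsilon_jr_i),\qquad \delta_0>0. \tag{3}$$

Eliminating $c_0$ and $j_0$ from (1) shows that $c_i=\delta_0\varepsilon_iu_i$ then solves (1), with

$$f_{i0}=r_i,\qquad f_{ij}=\frac{F_{ij}+\delta_0}{\delta_0\varepsilon_i\varepsilon_j}.$$

## 3. Linear Equations

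### 3.1. Continuous coefficients

**Lemma 3.1.** *Let $A$ be continuous of degree $0$, with spectrum in the open right half-plane. Let $b,b'\in L^{20}(M)$ have degrees $-1$ and $-2$. Then $\partial_t-A\Delta+b\cdot\nabla+b'$ is Fredholm of index zero from $W^{2,1}_{20}(M)$ to $L^{20}(M)$. For Hölder coefficients the same holds in parabolic Hölder spaces.*

*Proof.* Local estimates on backward cylinders need no condition at $t=0$. They show that the operator is semi-Fredholm. Deform it to $\partial_t-\Delta+\mu\rho^{-2}$ with $\mu$ large. This operator is invertible by the maximum principle: constants are barriers for existence, and $\rho+\rho^{-1}$ is a barrier for uniqueness among bounded solutions. ∎

We also use the partial Schauder estimate. If the coefficients are Hölder continuous and the right-hand side is in $L^\infty_tC^\alpha_x$, then $\nabla^2v$ and $\partial_tv$ are locally in $L^\infty_tC^\alpha_x$, with the usual bound [10]. For systems this follows in the same way, from the Gaussian bounds for frozen coefficients.

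A solution of a nonlinear problem on $M$ is called *regular* if the linearization in the unknowns and the available parameters is onto. By Lemma 3.1, finitely many parameters $\xi$ and equally many linear normalizations then make the linearization invertible.

### 3.2. Rough coefficients

Write $|v|_Q$ for the quadratic mean over $Q$, and $Q_r=B_r\times(t_0-r^2,t_0]$. Let $A_0(x)$ be bounded, symmetric and uniformly elliptic. Let $\mathcal P$ be a linear space of solutions of $\operatorname{div}(A_0\nabla v)=0$ that contains the constants. We say that $A_0$ has *decay $\gamma_1$ modulo $\mathcal P$* on $[r_0,1]$ if every solution in $B_R$ satisfies

$$\inf_{p\in\mathcal P}|v-p|_{B_r}\le C(r/R)^{\gamma_1}|v|_{B_R}\qquad(r_0\le r\le R\le1).$$

**Lemma 3.2.** *Assume this, and let $0<\beta'<\gamma_1\le1$. Suppose that*

$$\partial_tv-\operatorname{div}(A_0\nabla v)=\operatorname{div}F+f,\qquad r|F|_{Q_r}+r^2|f|_{Q_r}\le r^{\beta'}+\epsilon\quad(r_0\le r\le1).$$

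*Then*

$$\inf_{p\in\mathcal P}|v-p|_{Q_r}\lesssim(1+|v|_{Q_1})r^{\beta'}+\epsilon\qquad(r_0\le r\le1).$$

*If $\mathcal P$ consists of the constants, $A_0$ may be replaced by any $A(x,t)$ that is uniformly close to it.*

*Proof.* Let $g$ solve the homogeneous equation in $Q_R$. Since $\partial_tg$ solves it too, energy estimates give $\|\partial_tg(t)\|_{L^2(B_{R/2})}\lesssim R^{-1}|g|_{Q_R}$ in $Q_{R/2}$. In two dimensions this implies

$$r^2|\partial_tg(t)|_{B_r}\lesssim(r/R)|g|_{Q_R}.$$

Regard $\partial_tg(t_0)$ as the right-hand side of an elliptic equation. Campanato's iteration gives decay modulo $\mathcal P$ for $g(t_0)$ with any exponent below $\gamma_1$. The displayed bound transfers this decay to $Q_r$.

Now compare $v$ with the homogeneous solution having the same parabolic boundary values, and iterate again. The term $(A-A_0)\nabla v$ is absorbed by Caccioppoli's inequality. ∎

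In the plane, hole-filling always gives some positive decay modulo constants. Hence equations whose coefficients are measurable in $x$ and equicontinuous in $t$ satisfy uniform Hölder estimates.

Recall that uniformly elliptic coefficients *H-converge* if the corresponding solutions and fluxes converge weakly. We use the following facts [20]. The notion is local and follows from bounded a.e. convergence. Fine laminates converge to the tensor given by the lamination formula. The convergence passes to parabolic equations with coefficients equicontinuous in $t$.

For static coefficients, decay greater than $1/4$ is equivalent to one strict inequality between $B_1$ and some $B_{\Lambda^{-j}}$. By compactness it is therefore inherited by H-close coefficients, provided the spaces $\mathcal P$ converge.

Next consider (2) with rough frictions, parameters $\xi$, equally many normalizations $\mathcal N(u)=0$, and an additional force $F$. For continuous $u>0$ define $v=T(u,\xi)$ by

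$$\partial_tv+\operatorname{div}J+\mu\rho^{-2}(v-u)=0,\qquad \mathbf B(x,t,u,\xi)J+\nabla v=F.$$

On a small uniform neighbourhood of a compact set of functions $u$, the matrices $S(u)$ are close to smooth matrices with bounded derivatives. The energy method therefore defines $T$ for large $\mu$, and Lemma 3.2 makes it compact.

A compact isolated set $Z$ of solutions is called *robust* if $(u-T(u,\xi),\mathcal N(u))$ has nonzero Leray–Schauder degree around $Z$. This does not depend on $\mu$.

**Lemma 3.3.** *Let $Z$ be robust for static $\mathbf B$ and $F=0$. Suppose $\mathbf B_\ell^{-1}$ H-converges to $\mathbf B^{-1}$ for all $t<0$, $u$ and $\xi$, with uniform ellipticity and uniform continuity in $(t,u,\xi)$. Suppose $F_\ell\to0$ in a Morrey norm $\sup r^{1-\beta'}|F|_{Q_r}$, with $\beta'>0$ and the supremum over all centres. Then for large $\ell$ the degree on a small neighbourhood of $Z$ is unchanged. The solutions in this neighbourhood converge uniformly to $Z$, and their fluxes converge weakly.*

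*Proof.* Zeros of the linear homotopy between $T_\ell$ and $T$ are equicontinuous by Lemma 3.2. By H-convergence their limits are solutions for $\mathbf B$. So there are no zeros on the boundary of the neighbourhood. ∎

### 3.3. An equation with a slowly decaying mode

For scalar $\sigma$ we consider the *probe equation*

$$\partial_tw=\operatorname{div}\big(\sigma(\nabla w-K)\big). \tag{4}$$

By the strong maximum principle, its kernel on $M$ consists of the constants and its cokernel is spanned by a positive function $\zeta_\sigma$ of degree $-2$. Thus (4) is solvable exactly when

$$\langle K\rangle_\sigma:=\int_M\sigma K\cdot\nabla\zeta_\sigma=0.$$

**Lemma 3.4.** *There are a smooth even function $\sigma^0(\theta)>0$ and a smooth field $K^0=v(r,t)e_\theta$ with the following properties.*

a) *The equation $\operatorname{div}(\sigma^0\nabla\Phi)=0$ has a solution $\Phi=r^\gamma Y(\theta)$ with $0<\gamma<10^{-5}$, where $Y$ is odd and positive on $(0,\pi)$. Moreover, $\sigma^0$ has decay $1/\pi$ modulo $\operatorname{span}\{1,\Phi\}$.*

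b) *The mirror-odd solution of (4) for $(\sigma^0,K^0)$ satisfies $w=\mathfrak c(t)\Phi+O(r^\beta)$ as $r\to0$, with $\mathfrak c>0$.*

*Proof.* Take the values $2\epsilon,1,\epsilon$ on $(0,\frac\pi4),(\frac\pi4,\frac{3\pi}4),(\frac{3\pi}4,\pi)$. Let $(Y,\gamma^2)$ be the first Dirichlet eigenpair of $-(\sigma Y')'=\gamma^2\sigma Y$, with $\max Y=1$.

As $\epsilon\to0$ we have $\gamma\to0$. The function $\sigma Y'/\epsilon$ tends to $8/\pi$ on the first interval, to $-4/\pi$ on the last, and to an affine function in between. Hence $\int_0^\pi\sigma Y'>0$ for small $\epsilon$. Smooth $\sigma$, keeping it unimodal on $(0,\pi)$.

For a unimodal weight with maximum at $\theta_0$ we have $\int\sigma|y-y(\theta_0)|^2\le\pi^2\int\sigma|y'|^2$. So all other nonzero Neumann and Dirichlet eigenvalues are at least $\pi^{-2}$. Separation of variables proves a).

For b), take $v=r^{-1}\chi(r/(\epsilon'\sqrt{|t|}))$, where $0\le\chi\in C_c^\infty(0,\infty)$ and $\chi\ne0$. The Dirichlet solution of $-(\sigma^0y')'=1$ gives a barrier $y(\theta)$ in the upper half-plane. Hence $w$ is bounded independently of $\epsilon'$ and depends only on $x/\sqrt{|t|}$.

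In the variable $x/(\epsilon'\sqrt{|t|})$, these solutions converge as $\epsilon'\to0$ to a bounded solution of

$$\operatorname{div}(\sigma^0\nabla w)=(\sigma^0)'\chi(r)r^{-2}.$$

By Lemma 3.2 the coefficients of $\Phi$ converge too. Projecting onto $Y$ shows that the limiting coefficient is a nonzero multiple of $\int\sigma^0Y'\,d\theta\int\chi r^{-1-\gamma}dr$. Fix a small $\epsilon'$ and change the sign of $v$ if necessary. ∎

Now let $\sigma$ be static, even and close to $\sigma^0$ in the bounded a.e. sense. The positive solution in the upper half-plane that vanishes on the boundary is unique up to a factor, by the boundary Harnack principle [9]. Its odd extension $\Phi_\sigma$, normalized by $\Phi_\sigma(0,1)=1$, therefore has some degree $\gamma(\sigma)$. By compactness, $0<\gamma(\sigma)<10^{-5}$, and $\sigma$ has decay greater than $1/4$ modulo $\operatorname{span}\{1,\Phi_\sigma\}$.

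## 4. A Radial Solution with Anisotropic Friction

**Lemma 4.1.** *There exist $\Lambda>1$ and smooth radial complex functions $w,A$ on $M$ such that $\partial_tw=\operatorname{div}(A\nabla w)$, $A\ne0$, $|\arg A|<10^{-2}$, and $\partial_rw/r$ vanishes nowhere.*

*Proof.* Put $z=r^2/(4|t|)$, $w=|t|^{-i\omega}U(z)$ and $B=1/A$. The equation follows from

$$G'=U+BG,\qquad zU'=i\omega BG. \tag{5}$$

Choose a curve $G_0(z)$ as follows. It equals $z+z^2$ near $0$ and moves along the positive axis with $G_0'>1$. It then follows, at high speed, an almost radial outward spiral to the negative axis. It continues outward along that axis and finally becomes constant. Then $B_0=(G_0'-1)/G_0$ is smooth and nonzero, and we can arrange $|\arg B_0|<10^{-3}$.

Let $G=G_0(1+z)^{-i\omega}$. Let $U$ be the smooth solution of $zU'+i\omega U=i\omega G'$, and set $B=(G'-U)/G$. Then (5) holds.

For large $z$ we have $G'=O(\omega/z)$. Hence $z^{i\omega}U=1+O(\omega)$ there, and this function is smooth in $1/z$. It follows that $B=B_0+O(\omega)$ uniformly. Fix a small $\omega>0$ and put $\Lambda=e^{\pi/\omega}$. Finally, $\partial_rw/r=2i\omega|t|^{-i\omega}BG/r^2$ has no zero on $M$. ∎

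A *gate profile* is a positive function $\psi=\operatorname{div}X$, where $X$ is a smooth radial vector field of degree $1$. Its flux is $-\partial_tX$.

Gate profiles are dense among smooth positive radial functions, in the supremum norm of any number of spatial derivatives. Indeed, take $X=r^{-1}\int_0^r\psi\,r'dr'\,e_r$. Then $X-X(\cdot,0)=O(\rho\tau\log(2/\tau))$, and this difference can be cut off near $t=0$.

**Lemma 4.2.** *There are $\lambda,r_0>0$, gate profiles $\psi_1,\psi_2,\psi_3$ and a smooth radial $w:M\to\mathbb R^3$ such that*

$$\partial_tw=\operatorname{div}(R^{-1}\nabla w),\qquad R=\lambda(3I-\mathbf 1\otimes\mathbf 1)+\operatorname{diag}(r_0+\psi_j).$$

*The vector $\partial_rw/r$ vanishes nowhere. The solution is regular in the radial class, with the $\psi_j$ as parameters.*

*Proof.* **Step 1.** Identify $\mathbb C$ with $\mathbf 1^\perp\subset\mathbb R^3$. Let $E$ be the direction of $\partial_rw/r$ in Lemma 4.1. On $\mathbf 1^\perp$ define

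$$\mathsf K=\operatorname{Re}A\;I+\operatorname{Im}A\,(E\otimes iE+iE\otimes E),$$

and put $\mathsf K\mathbf 1=\frac{11}8|A|\mathbf 1$. Then $\partial_tw=\operatorname{div}(\mathsf K\nabla w)$, and $\mathsf K/|A|$ is close to $I+\frac18\mathbf 1\otimes\mathbf 1$.

This solution is regular with respect to symmetric variations of $\mathsf K$. Indeed, a cokernel element $\zeta$ must satisfy $\nabla\zeta=0$, and a nonzero function of $t$ of degree $-2$ is not integrable on $M$. Fix a finite-dimensional family $\mathsf K_\xi$ that spans the cokernel.

**Step 2.** Put $L=\lambda(3I-\mathbf 1\otimes\mathbf 1)$. Letting the $a_j>0$ tend to $0$ or $\infty$ in $(L+\operatorname{diag}a)^{-1}$ produces the matrices

$$0,\qquad \frac{e_j\otimes e_j}{2\lambda},\qquad \frac{2e_j\otimes e_j+2e_l\otimes e_l+e_j\otimes e_l+e_l\otimes e_j}{3\lambda}.$$

For small $\lambda$, the values of $\mathsf K_\xi$ lie in the interior of their convex hull. Choose a smooth loop of positive vectors $a$ passing near all these limits. By a partition of unity, choose smooth positive probability densities on the loop whose means are the values of $\mathsf K_\xi$. Reparametrizing gives a smooth function $a(s;\mathsf K)>0$, 1-periodic in $s$, with

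$$\int_0^1(L+\operatorname{diag}a(s;\mathsf K))^{-1}ds=\mathsf K.$$

Insert $s=\ell\log|t|/(2\log\Lambda)$ with $\ell\in\mathbb N$, and cut off to a constant in $\{\tau<1/\ell\}$. The resulting conductivities $\mathsf K_{\ell,\xi}$ are smooth on $M$. They and their $\xi$-derivatives have bounded spatial derivatives, and converge weakly to $\mathsf K_\xi$ and its $\xi$-derivatives.

**Step 3.** Add to the equation a combination $\sum d_i\zeta_i$ of functions complementing the range, and normalize the kernel. For $\mathsf K_\xi$ this problem is uniquely solvable, $d(0)=0$, and $d'(0)$ is invertible.

For $\mathsf K_{\ell,\xi}$, energy estimates bound all spatial derivatives of solutions independently of $\ell$. By compactness the augmented problems are uniformly solvable. Their solutions converge together with their spatial derivatives, and $d_\ell\to d$ in $C^1$. So $d_\ell$ has a nondegenerate zero for large $\ell$, and $\partial_rw/r$ remains nonzero.

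Finally choose $r_0<\min a_j$. Approximate $a_j-r_0$ by gate profiles and its $\xi$-derivatives by differences of gate profiles. The same argument applies. ∎

**Proposition 4.3.** *There is a mirror-symmetric system (2), called the host, whose frictions are constant in the frame $(e_r,e_\theta)$. It has a positive radial solution that is regular in the mirror-symmetric radial class, with links as parameters. Moreover:*

a) *a nonnegative combination $K$ of its fluxes is as close to $K^0$ as we wish;*

b) *two mirror-even nonnegative combinations $J^\pm$ of its fluxes satisfy $\langle J^+\rangle_\sigma\langle J^-\rangle_\sigma<0$ for $\sigma=1$ and $\sigma=\sigma^0$.*

*Proof.* **Step 1: the gates.** For a gate profile $\psi$ with flux $J$, write $\langle\psi\rangle=\langle J\rangle_1=\int_M\zeta_1\partial_t\psi$.

Neither $\langle\cdot\rangle_1$ nor $\langle\cdot\rangle_{\sigma^0}$ vanishes on all fluxes $-\partial_tX$. Otherwise $\int\sigma\zeta_\sigma\,d\theta$ would satisfy $\partial_t\partial_r(\cdot)=0$. Having degree $-2$ and being integrable on $M$, it would vanish, contrary to positivity. Choose $\psi^+$ on which both functionals are nonzero, with $\langle\psi^+\rangle=1$, and put $\psi^-=C-\psi^+>0$.

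Local jets of gate profiles are arbitrary. So there are large gate profiles $\Xi_a$ with $\langle\Xi_a\rangle=0$ that together embed $M_{\rm rad}$. Our gates are $\psi_1,\psi_2,\psi_3,\psi^\pm$ and $\psi_a=\Xi_a-\psi^+$. For perturbed gates we define

$$\Xi_a(\psi)=\psi_a-\langle\psi_a\rangle\psi^+/\langle\psi^+\rangle.$$

**Step 2: a reduced system.** Put $V=-R^{-1}\partial_rw$ and couple the equation of Lemma 4.2 to

$$\partial_t\psi_i+\operatorname{div}J_i=0,\qquad J_i=\big(-\partial_r\psi_i+\psi_i\,B_i(\Xi(\psi))\cdot V\big)e_r. \tag{6}$$

Since $V/r\neq0$ and $\Xi$ is an embedding, there are smooth functions $B_i$ for which our gates solve (6). Variations of $B_i$ produce arbitrary smooth radial fluxes. So the gate components of a cokernel element have zero gradient and vanish. The other components vanish by Lemma 4.2. Thus the solution is regular.

The functions $(1+\vartheta\cdot\Xi)^{-1}$, with small $\vartheta\ge0$, $\vartheta\neq0$, span a dense set in $C^k$ for every $k$, since their $\vartheta$-derivatives give all polynomials. By the implicit function theorem we may assume

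$$B_i\cdot V=\sum_lb_{il}V_l,\qquad V_l=\frac{V_{j(l)}}{1+\vartheta_l\cdot\Xi(\psi)},$$

with finitely many real parameters $b_{il}$. We include enough functions $V_l$ to approximate $K^0\cdot e_\theta$ as well.

**Step 3: realization.** Let $k>0$ be small. We use the following species, each together with its mirror image.

| species | weight | friction | ansatz |
|---|---|---|---|
| carrier $j=1,2,3$ | $1$ | $k^2r_0I+k^{-1}(e_r-ke_\theta)^{\otimes2}$ | $u=1+k^{1/4}w_j$, $J=k^{1/4}W_je_r+k^{-3/4}V_je_\theta$ |
| gate $i$ | $k^{7/4}$ | $\begin{pmatrix}1&1\\1&2\end{pmatrix}^{-1}$ | $u=\psi_i$, $J=O(1)$ |
| rotor $l$ | $1$ | $\operatorname{diag}(1,k^2)$ | $u=1+k^2w_l$, $J=k^2W_le_r+k^{-1/2}V_le_\theta$ |

The links, together with their mirror images, are:

- $k^2\lambda$ between distinct carriers;
- $k^2/2$ between carrier $j$ and both gate $j$ and its mirror image;
- $k^{9/4}$ between rotor $l$ and carrier $j(l)$;
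- $k^2\vartheta_{la}/2$ between rotor $l$ and both gate $a$ and its mirror image, and likewise $k^2\xi_l/2$ for $\psi^+$;
- $k^{9/4}(C+b_{il})$ between gate $i$ and rotor $l$, and $k^{9/4}C$ between gate $i$ and the mirror rotor.

A gate is tied by equal links of order $k^2$ to a species and to its mirror image. Their large azimuthal fluxes therefore cancel exactly in the gate equation. After division by their leading powers of $k$, all flux relations are smooth in $k^{1/4}$.

At $k=0$ the carrier relations are $W_j=V_j$ and $RV=-\partial_rw$. The gate feels the force $\psi_i\sum_lb_{il}V_l\,e_\theta$, which its friction tensor converts into the radial flux in (6). The rotor relations are

$$\Big(1+\sum_a\vartheta_{la}\psi_a+\xi_l\psi^+\Big)V_l=V_{j(l)},\qquad W_l+\partial_rw_l=\sum_a\vartheta_{la}J_{a,r}+\xi_lJ_{\psi^+,r}.$$

The heat equation for $w_l$ is solvable exactly when $\sum_a\vartheta_{la}\langle\psi_a\rangle+\xi_l\langle\psi^+\rangle=0$. This determines $\xi_l>0$ nondegenerately and turns the bracket into $1+\vartheta_l\cdot\Xi(\psi)$.

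Azimuthal fluxes depending only on $(r,t)$ are solenoidal. So at $k=0$ we recover Step 2, and the implicit function theorem gives a regular solution for small $k$. Rotor fluxes give $K$. The fluxes of $\psi^\pm$, added to their mirror images, give $J^\pm$. ∎

## 5. Isotropic Friction

We call a $D_n$-symmetric host, together with a probe coefficient $\sigma$, *admissible* if the following hold.

**(H1)** It has a robust set $Z$ of positive solutions in the $D_n$-symmetric class.

**(H2)** With $(u,\xi)$ frozen near the values taken on $Z$, its symmetric static solutions have decay greater than $1/4$ modulo constants.

**(H3)** For every solution in $Z$, the sign conditions of Proposition 4.3 b) hold for $1$ and $\sigma$. The mirror-odd part of the solution of (4) equals $\mathfrak c(t)\Phi_\sigma+O(r^\beta)$ with $\mathfrak c>0$.

Admissibility is inherited along uniformly elliptic H-convergent sequences of hosts, and under bounded a.e. approximation of $\sigma$ by even functions. For (H1), (H2) and the signs, this is Section 3.2. For $\mathfrak c$, note that (H2) and Lemma 3.2 give $r|K|_{Q_r}\lesssim r^\beta$. A second application of Lemma 3.2 determines $\mathfrak c$ from $w$ on $Q_r$, up to an error $O(r^{\beta-\gamma})$. Hence $\mathfrak c$ converges whenever $w$ does.

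**Proposition 5.1.** *For some $n$ there is an admissible host whose frictions are smooth, positive, scalar static functions.*

*Proof.* The host of Proposition 4.3 is admissible for large $n$. To see this, decompose a kernel element of its linearization into angular modes. The radial mode vanishes by regularity. For the remainder $v$, testing with $\rho^{-2}S(u)v$ and using Wirtinger's inequality gives

$$\int_M\rho^{-2}|\nabla v|^2\le C\int_M\rho^{-4}|v|^2\le Cn^{-2}\int_M\rho^{-2}|\nabla v|^2.$$

So $v=0$ and the local degree is $\pm1$.

A static solution has no net flux through circles. Subtracting circular means shows that its energy $E(r)$ on $B_r$ satisfies $E\le Cn^{-1}rE'$. This gives (H2). Property (H3) follows from Lemma 3.4.

Work now in a fundamental domain for $D_n$ and the scaling, and extend by symmetry. Write the friction of one species $j$ as $r_*I+\varpi\,\mathsf n\otimes\mathsf n$ with $|\mathsf n|=1$. Replace it by a laminate with normal $\mathsf n$, having scalar friction $r_*+\varpi/f$ on a fraction $f$ and $r_*$ elsewhere. The layers are spirals or circles.

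Let $\mathcal Q$ be the friction form of the whole system with scalar friction $r_*$ for this species. The effective form is

$$\min_y\Big[(1-f)\mathcal Q(J-fy\otimes\mathsf n^\perp)+f\mathcal Q(J+(1-f)y\otimes\mathsf n^\perp)+\frac{\varepsilon_j\varpi}{u_j}|J_j+(1-f)y_j\mathsf n^\perp|^2\Big].$$

As $f\to0$ it converges uniformly to $\mathcal Q(J)+\varepsilon_j\varpi u_j^{-1}(\mathsf n\cdot J_j)^2$, which is the original form.

First fix a small $f$, and then take the layers fine. Both steps preserve admissibility. Treat the species one after another and finally mollify. ∎

## 6. Slow Species

In this section and the next, $t$ is the time variable of the slow species. We consider

$$\partial_t\phi_i+\operatorname{div}J_i=0,\qquad \nabla\phi_i+J_i+\sum_jf_{ij}(\phi_jJ_i-\phi_iJ_j)=\phi_ib_i+e_i, \tag{7}$$

with solenoidal *drifts* $b_i$. Each species has level $1$, $2$ or $3$. The constants $f_{ij}\ge0$ are symmetric within a level and vanish if $j$ has a higher level than $i$. The flux matrix is similar to a strictly diagonally dominant one, so Lemma 3.1 applies.

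Until further notice $e=0$. Put

$$a_i=1+\sum_jf_{ij}\phi_j,\qquad K_i=b_i+\sum_jf_{ij}J_j,\qquad q_i=\phi_i/a_i.$$

Then $J_i=(\phi_iK_i-\nabla\phi_i)/a_i$, and (7) is equivalent to

$$\operatorname{div}K_i=-\partial_ta_i,\qquad K_i\cdot\nabla q_i=\operatorname{div}(\nabla\phi_i/a_i)-a_i\partial_tq_i. \tag{8}$$

So we can prescribe $\phi$ and solve for the drifts.

Let $s=x_1/\rho$. The *poles* are the two rays $\{s=\pm1\}\subset\{t=0\}$. We have $\partial_1s=(1-s^2)/\rho$ and $|\nabla s|\le(1-s^2)^{1/2}/\rho$. Call a smooth $q$ *monotone* if $\partial_1q\ne0$ off the poles and if, near the poles, $q$ is a function of $s$ with $q'\ne0$.

**Lemma 6.1.** *Let $q$ be monotone. Let $d,g$ be smooth of degree $-2$, with $g=X\cdot\nabla q$ for a smooth field $X$. Then there is $K$ with*

$$\operatorname{div}K=d,\qquad K\cdot\nabla q=g,\qquad |K|\lesssim\rho^{-1}\log(2/\tau).$$

*Proof.* After a change of the variable $x_1$, equal to the identity near the poles, $q$ is a function of $s$. Fields are transformed by the Piola rule.

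Use the coordinates $(m,x_2)$, where $m=x_1/\varsigma$ and $\varsigma=(x_2^2+|t|)^{1/2}$. The area element is $\varsigma\,dm\,dx_2$. Put $K=X+Y$, where $Y$ is tangent to the level curves of $m$ and

$$\varsigma Y_2=\int_0^{x_2}\varsigma\,(d-\operatorname{div}X)\,dx_2$$

at fixed $m$. The integrand is $O(\varsigma^{-1}(1+m^2)^{-1})$, and $|Y_1|\le|m||Y_2|$. The bound follows. ∎

Suppose $\phi$ and $a$ are functions of $s$ near the poles. There $\partial_ts=\pm1/(2\rho^2)$ and $\Delta s=\mp1/\rho^2$. So the last right-hand side in (8) vanishes on the poles exactly when

$$\phi'/\phi=a'/(a+2)\quad\text{at }s=\pm1. \tag{9}$$

In that case it is a smooth combination of $x_2^2$ and $t$. Since $x_2\partial_2s=-sx_2^2/\rho^2$ and $x\cdot\nabla s=s|t|/\rho^2$, it has the form $X\cdot\nabla q$ required in Lemma 6.1.

Condition (9) is easy to arrange. Suppose that $a'\neq0$ and that $\phi'$ is zero or has the sign opposite to $a'$. Interpolate $\phi'/\phi$ to $a'/(a+2)$ in a small neighbourhood of the poles. This changes $\phi$ uniformly little and makes $q$ monotone there, because $|a'/(a+2)|<|a'/a|$. We call this the *end correction*.

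**Lemma 6.2.** *Let $\psi>0$ be smooth on $M$ and constant near each pole. There is a system (7) with a smooth positive solution whose last component is uniformly as close to $\psi$ as we wish. The solution is regular with respect to smooth drifts. Its drifts, and the variations needed for regularity, vanish near $t=0$.*

*Proof.* **Step 1.** Take three directions at angles of $120^\circ$, the first being $e_1$, and let $s_1,s_2,s_3$ be the corresponding functions. Link three species of level 1 with $f_{ij}=1$. Let $\phi_i=2+s_i$, with end correction.

Near its own poles, species $i$ has $a_i=5-s_i$. The corrections of the other two species have small gradients and lie away from these poles. Hence $q_i$ is monotone in its direction, and (9) holds.

The sum $P_-=\phi_2+\phi_3$ satisfies $\partial_1P_-<0$ off the poles and equals $4-s$ near them. The opposite triple gives $P_+$, with $\partial_1P_+>0$ off the poles and $P_+=4+s$ near them.

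At level 2 take $a=1+fP_-$ and a nondecreasing function $\chi(s)\ge1$, with end correction. We let $\chi'/\chi$ be very large on the range of $s$ where $\psi$ is not locally constant, and $\chi$ be constant near $\pm1$ before the correction. Taking $f$ small makes the corrected end slopes smaller than $1/2$ in modulus.

At level 3 take $a=1+\chi+P_+$ and $\phi=\psi$, with end correction. The quotient $q$ is monotone because $\log a$ is steeper than $\log\psi$. Lemma 6.1 now gives drifts $b\in L^{20}(M)$ for all eight species.

**Step 2.** The drift variations have dense range in $L^{20}(M)$. Indeed, let $g_i$ be smooth and vanish near all poles. By Lemma 6.1, solve

$$\operatorname{div}\dot K_i=\sum_jf_{ij}g_j,\qquad \dot K_i\cdot\nabla q_i=g_i-q_i\sum_jf_{ij}g_j.$$

Then $\dot J_i=q_i\dot K_i$ has divergence $g_i$, and $\dot b_i=\dot K_i-\sum_jf_{ij}\dot J_j$ is solenoidal. By Lemma 3.1 the solution is regular in $W^{2,1}_{20}$.

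All these drifts have stream functions of size $O(\log^2(2/\tau))$. Cutting the stream functions off near $t=0$ and mollifying approximates the drifts in $L^{20}$ by smooth ones that vanish near $t=0$. The implicit function theorem and parabolic regularity finish the proof. ∎

The same holds for any direction in place of $e_1$. Every smooth positive static function extends to a positive function on $M$. The extension is a sum of two positive functions, each constant near the poles of a suitable direction. Hence *the traces at $t=0$ of sums of such species are uniformly dense among positive continuous static functions*.

Write the angular component of order one of a function as $re^{i\theta}g(r,t)$.

**Lemma 6.3.** *There are finitely many systems as in Lemma 6.2 such that linear combinations of their components have the following properties.*

a) *Their angular means embed $M_{\rm rad}$.*

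b) *At each point of $M_{\rm rad}$, two of them have order-one coefficients $g,\tilde g$ with $g\ne0$ and $r^{-1}(g\,\partial_r\tilde g-\tilde g\,\partial_rg)\ne0$.*

*Proof.* Fix one system and consider its last species. Outside a small neighbourhood of the poles we still have $\partial_1q\ne0$. The linearized equation is

$$\mathcal L\dot\phi+\dot b\cdot\nabla q=0,\qquad \mathcal L\dot\phi=\partial_t\dot\phi+\operatorname{div}\big((\dot\phi K-\nabla\dot\phi)/a\big).$$

Let $\dot\phi$ be smooth, supported in $\{|s|\le1/2\}$, and satisfy $\mathcal L\dot\phi=0$ at $t=0$. Then $\mathcal L\dot\phi/\partial_1q=O(\tau/\rho)$ is integrable along the level curves of $q$. Integration gives a solution $\dot b=\nabla^\perp\Psi$, where $\Psi$ and its scaled spatial derivatives are bounded.

Multiply $\Psi$ by a cut-off function of $\log\tau/\log\epsilon$ that vanishes near $t=0$. The residual in the linearized equation is $O(1/|\log\epsilon|)$, together with its spatial derivatives.

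By regularity and the partial Schauder estimate, there are nearby exact solutions whose difference quotients approximate $\dot\phi$. The approximation includes $\partial_t\dot\phi$ and any fixed number of spatial derivatives. These solutions are again as in Lemma 6.2.

For $t<0$ the jets of the angular components of $\dot\phi$ are arbitrary; for $r>0$ use a bump function in $\theta$. At $t=0$ the spatial jets are arbitrary. The time derivative of the mean can also be changed independently there, by adding $(r-r_1)^2$ times such a bump to the trace. Thus these functions separate points and tangent vectors of $M_{\rm rad}$, and give b) locally. Compactness concludes the proof. ∎

We now fix one finite family of slow species, with solution $\phi^0$ and drifts $b^0$. It contains the systems of Lemma 6.3. It also contains enough species to approximate the frictions of Proposition 5.1 and $1/\sigma^0$ by expressions

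$$r^0+\sum_ig_i\phi_i(\cdot,0),\qquad r^0>0,\quad g_i\ge0, \tag{10}$$

so closely that admissibility is preserved. Rotated and reflected copies are added so that these expressions have exactly the required symmetries.

Let $z$ denote the finite-dimensional drift variation needed for regularity. Choose $\epsilon_1>0$ such that $b^0$ and all $z$ are supported in $\{\tau\ge\epsilon_1\}$.

Let $\|e\|_s$ be the least constant bounding $e$ and $\rho\operatorname{div}e$ by $\rho^{-1}\tau^{-\beta/2}$ in the following sense: at every time, the scale-invariant $C^\alpha$ norms on discs of radius $\rho/2$ obey this bound. It controls $e$ and $\operatorname{div}e$ in $L^{20}(M)$.

For $\|e\|_s\le\delta$ with $\delta$ small, (7) with drifts $b^0+z$ has a unique normalized solution $(\phi,J,z)$ near the reference solution. It satisfies

$$\|\phi-\phi^0\|_{W^{2,1}_{20}}+|z|\lesssim\delta,\qquad \|J\|_s\lesssim1. \tag{11}$$

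By the partial Schauder estimate, $\nabla^2(\phi-\phi^0)$ and $\partial_t(\phi-\phi^0)$ are $O(\delta\tau^{-\beta/2})$ in $C^\alpha_x$ on $M$.

Let $\mathcal A=\{\tau>\epsilon_1/2\}$. For small $\delta$, the embedding in Lemma 6.3 a) remains bi-Lipschitz on $\mathcal A$ and separates its points from all others. We still have $g\ne0$ in b). The error in $\partial_rg$ near $r=0$ is $O(\delta r^\alpha)$, so the Wronskians in b) remain nonzero on

$$\mathcal A_\delta=\mathcal A\cap\{r>C\delta^{1/(1-\alpha)}|t|^{1/2}\}.$$

## 7. Approximation of the Drifts

Given $\phi$ as in (11), let $1/\sigma(x,t)$ be the expression (10) for the probe, evaluated at time $t$. Put $\sigma_*=\sigma(\cdot,0)$ and $\gamma=\gamma(\sigma_*)$.

For $t<0$, let $\Phi(\cdot,t)$ be the odd solution of $\operatorname{div}(\sigma\nabla\Phi)=0$ such that $\nabla(\Phi-\Phi_{\sigma_*})$ is square integrable at infinity. It exists by the Lax–Milgram lemma, since $|\sigma-\sigma_*|\lesssim\tau^{1/2}$. It has degree $\gamma$ and is positive for $x_2>0$. By Hopf's lemma, $\nabla\Phi(0,t)\ne0$.

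For a continuous positive function $\mathfrak c(t)$ of degree $-\gamma$, put

$$W^0=-\mathfrak c\,\sigma\nabla\Phi.$$

This field is solenoidal, and $\|W^0\|_s<\infty$ because $\gamma<\beta$.

In this section we omit the divergence from the norm $\|\cdot\|_s$, which changes nothing for solenoidal fields. The projection $P$ is bounded in this norm: at fixed time the weight is $(1+r)^{\beta-1}$, and $0<1-\beta<2$.

**Lemma 7.1.** *Let $\mathcal W$ be the smallest closed space that contains $W^0$ and is invariant under $O(2)$ and under all maps $V\mapsto P(\phi_iV)$. Then every $b_i^0+z_i$ has distance at most $C\delta^2$ from $\mathcal W$.*

*Proof.* Complexify, and let $\mathcal F=\{F:PF\in\mathcal W\}$. This space contains gradients. It contains $\psi V$ whenever $V\in\mathcal W$ and $\psi$ is an angular component of a combination of the $\phi_i$.

All fields below are continuous in $t<0$ and have a Hölder exponent in $x$ greater than $\alpha$. So angular averaging and approximation by smooth fields are legitimate.

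**Step 1: order zero.** If $F\in\mathcal F$ and $v$ is the angular mean of $F\cdot e_\theta$, then $ve_\theta\in\mathcal W$. Multiplication by a radial function keeps such a field solenoidal. Hence $\mathcal W$ contains $G(\bar\psi)ve_\theta$ for every polynomial $G$ in the embedding functions $\bar\psi$.

Let $\mathcal U\subset\mathcal A\cap\{r>0\}$ be the set where some such $v$ is nonzero. Polynomial approximation shows that $\mathcal W$ contains all smooth azimuthal fields of order zero supported in $\mathcal U$. Multiplying by order-one components gives all azimuthal forces of order one supported in $\mathcal U$.

Since $W^0(0,t)\ne0$, the product of $W^0$ with the conjugate of an order-one component shows that $\mathcal U$ meets every time slice. Take $F=ye^{i\theta}e_\theta$, with $y\ge0$ supported in $\mathcal U$ and nonzero on a given slice. Then $PF=F-\nabla p$, where $\Delta p=iye^{i\theta}/r$.

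The radial Green function of order one is positive. Thus $PF\cdot e_\theta\neq0$ at every point of the slice with $r>0$ outside the support of $y$. Multiplying by a conjugate order-one component shows that $\mathcal U=\mathcal A\cap\{r>0\}$.

**Step 2: order one.** From now on all supports lie in $\mathcal A_\delta$. For a radial field $U$ of angular order $m\ne0$, the field

$$V[U]=U+\frac{ir}m(\operatorname{div}U)e_\theta$$

is solenoidal. Let $p$ have order one. Since $\nabla p$ and all azimuthal forces of order one lie in $\mathcal F$, we have $V[\partial_rp\,e_r]\in\mathcal W$.

Multiply by an embedding function $\bar\psi$, and subtract $\nabla(\bar\psi p)$ and azimuthal terms. This gives $p\,\partial_r\bar\psi\,e_r\in\mathcal F$. At each point some $\partial_r\bar\psi$ is nonzero. So $\mathcal F$ contains all forces of order one.

**Step 3: all orders.** Suppose $\mathcal F$ contains all forces of order $m\ne0$. For $g,\tilde g$ as in Lemma 6.3,

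$$re^{i\theta}\big(g\,V[\tilde gU]-\tilde g\,V[gU]\big)=\frac{ir^2}me^{i\theta}(g\,\partial_r\tilde g-\tilde g\,\partial_rg)\,U_r\,e_\theta.$$

This yields all azimuthal forces of order $m+1$. The products $re^{i\theta}g\,V[U]$ then yield the radial ones. By induction and conjugation, $\mathcal F$ contains every smooth force of mean order zero excluded or included as in Step 1, that is, every smooth force supported in $\mathcal A_\delta$ whose order-zero part is azimuthal.

**Step 4: the origin.** The rotation average of $b_i^0+z_i$ is azimuthal and vanishes at $r=0$. It lies in $\mathcal W$ by Step 1.

The remainder has zero curl at $r=0$. After subtraction of a smooth gradient it is therefore $O(r^2|t|^{-3/2})$. Cutting it off outside $\mathcal A_\delta$ costs $O(\delta^{(2-\alpha)/(1-\alpha)})$, which is $O(\delta^2)$. ∎

We next express these operations by linear diffusion equations. The *probes* are the translates of $W^0$ under a large group $D_{n'}\supset D_n$, and we include the corresponding translates of all slow species. The mirror image of a probe has the same $\sigma$ and the opposite field. We call it the *twin* of that probe.

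**Lemma 7.2.** *Let $(\phi,\mathfrak c)$ range over a compact set. There are $n'$ and a finite $D_{n'}$-equivariant family of fields $V=(V_l)$ solving*

$$V+P\big((\Theta-C)V\big)=DW^0. \tag{12}$$

*Here $W^0$ denotes the vector of all probe fields, $\Theta=\operatorname{diag}(\vartheta_l\phi_{i(l)})$ with $\vartheta_l\ge0$, $C=C^T\ge0$ entrywise, and $D\ge0$ entrywise. The norms of $\Theta$ and $C$ can be made arbitrarily small. Moreover:*

a) *each $V_l$ has a twin, with the same entry of $\Theta$ and the opposite field;*

b) *there are bounded continuous coefficients $y_{il}(\phi,\mathfrak c,z)\ge0$ with*

$$\Big\|\sum_ly_{il}V_l-b_i^0-z_i\Big\|_s\le C'\delta^2,$$

*where $C'$ is independent of $\delta$.*

*Proof.* If $V'+\vartheta P(\phi_iV')=V$, then $(V-V')/\vartheta\to P(\phi_iV)$ as $\vartheta\to0$. Hence finite triangular systems of such equations, together with rational rotations and reflections, generate a dense subspace of $\mathcal W$. Double each system by exchanging the probes with their twins. Negative coefficients then become nonnegative coefficients of twins.

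A system that gives the required accuracy at one pair $(\phi,\mathfrak c)$ does so nearby. Take a finite cover, combine the systems, and use a partition of unity in the coefficients $y_{il}$. Close the family under a group $D_{n'}$ containing all rotations used.

Finally multiply the unknowns of the $j$-th generation by $\mu^j$ and add the transposed couplings. In the original variables these additions are $O(\mu^2)$. For small $\mu$, a Neumann series gives (12). ∎

## 8. Proof of Theorem 1.1

From now on $t$ is the time of the host, and the slow species depend on $(x,\kappa t)$. Let $\kappa\in\Lambda^{-2\mathbb N}$ be small, and put

$$h=\kappa^{1/4000},\qquad \rho_\kappa=(r^2+\kappa|t|)^{1/2}.$$

Then $\kappa^{\beta/2}=h^{20}$ and $\kappa^{-\gamma}\le h^{-0.04}$.

The norm $\|\cdot\|_s$ now uses discs of radius $\rho_\kappa/2$ and the weight $\rho_\kappa^{-1}(\rho_\kappa^2/\kappa|t|)^{\beta/2}$. Define $\|\cdot\|_o$ in the same way, with the weight $\rho_\kappa^{-1}(\rho^2/|t|)^{\beta/2}$. Both norms include the divergence, and

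$$\|F\|_s\le\|F\|_o\le\kappa^{-\beta/2}\|F\|_s.$$

*Plan of the proof:* We define a system (2) with constant frictions. Its equations are those already solved, up to error forces. We treat these forces as unknowns, estimate them, and conclude by degree theory.

The constants are chosen in the following order: $\delta$, the system of Lemma 7.2, a small number $\nu$, and finally $\kappa$. We put $\delta_0=\kappa^{10}$.

**Step 1: the mixture.** It is $D_{n'}$-equivariant and consists of:

- one copy of the host for each coset of $D_n$;
- the slow species, with weights $\varepsilon_i=h^{15}\nu^{\rm level}$, frictions $1/\kappa$ and fluxes $\kappa J_i(x,\kappa t)$;
- the probes, one *relay* for each $V_l$, and one *driver* for each slow species.

The species of the last three kinds have weight $1$, concentration $1+\eta w$ and flux $\eta W$. We take $\eta=h^8$ for probes, $\eta=h^{12}$ for relays and $\eta=h^{14}$ for drivers. The links are as follows.

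| partners | link |
|---|---|
| slow $i$, slow $j$ of no higher level | $\varepsilon_if_{ij}/\kappa$ |
| host species or probe, slow $i$ | its weight times $g_i$ from (10) |
| relay $l$, slow $i(l)$ | $\vartheta_l$ |
| probe, relay | $h^4D$ |
| relay, relay | $C$ |
| relay $l$, driver $i$ | $h^2y_{il}$ |
| driver $i$, slow $i$ | $\kappa^{-\gamma/2}h^{-14}\varepsilon_i$ |
| host species, species of amplitude $\eta$ | $\eta$ times its coefficient in $K$ or $\hat K$ below |

The host keeps its internal links. The nominal frictions are the constants $r^0$ in (10) for the host and the probes, and $1$ for relays and drivers. From each we subtract the links of that species with other non-slow species, divided by its weight, apart from the internal host links. The frictions remain positive.

Insert this ansatz into (2) and (3). The slow species solve (7) with drifts $b^0+z$ and some force $e$. The host solves its equation with the frictions (10), evaluated at $(x,\kappa t)$, and some force $F^{\rm h}$. The other flux relations are

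$$
\begin{aligned}
\sigma^{-1}W+\nabla w&=K+\hat K+F^{\rm p}&&\text{(probes)},\\
(I+\Theta-C)V+\nabla v&=DW+\hat K+F^{\rm r}&&\text{(relays)},\\
U_i+\nabla\tilde w_i&=\textstyle\sum_ly_{il}V_l+\hat K+F^{\rm d}&&\text{(drivers)},
\end{aligned}\tag{13}
$$

together with the continuity equations.

For each species, $\hat K=\xi_+J^++\xi_-J^-$ is chosen so that its equation is solvable on $M$. Here $\xi_\pm$ are the positive and negative parts of one real number. By (H3) and Section 3.3, this number is uniquely determined and bounded. For the relays, whose matrix is close to $I$, this follows by contraction. We normalize the means of $w,v,\tilde w$ to be zero.

Regard $X=(e,F^{\rm h},F^{\rm p},F^{\rm r},F^{\rm d})$ as an unknown in the convex set $\mathcal X$ of equivariant forces satisfying

$$\|e\|_s\le\delta,\quad\|F^{\rm h}\|_o\le h^{15.5},\quad\|F^{\rm p}\|_o\le h^{7.5},\quad\|F^{\rm r}\|_o\le h^{3.5},\quad\|F^{\rm d}\|_o\le h^{0.5}.$$

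This set is compact in $H^{-1}(M)$.

Given $X$, Section 6 determines $(\phi,J,z)$. As $\kappa\to0$, the coefficients $\phi(x,\kappa t)$ converge boundedly a.e. to their traces and are equicontinuous in $t$. The four small forces tend to zero in the Morrey norm with $\beta'=10^{-5}$.

By Lemma 3.3, for small $\delta$ and $\kappa$ the host equation has nonzero degree on a fixed neighbourhood $\mathcal O$ of $Z$, with no zeros on $\partial\mathcal O$, for every $X\in\mathcal X$. Let $\mathcal S$ be the compact set of pairs consisting of $X$ and a host solution in $\mathcal O$. On $\mathcal S$ we solve (13) successively. Lemma 3.2 and compactness show that the solutions are uniformly bounded and equicontinuous.

**Step 2: estimates near the origin.** By scaling it suffices to consider $t_0\in[-\Lambda^2,-1]$. We use the cylinders $Q_r$ at $(0,t_0)$ with $\sqrt\kappa\le r\le1$.

The decay properties of the static coefficients also hold for the coefficients frozen at $t_0$, on $[\sqrt\kappa,1]$. Indeed, above a fixed multiple of $\sqrt\kappa$ these coefficients are H-close to the static ones at every scale. The finitely many remaining scales affect only the constant.

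For the host, freeze $u$ at $(0,t_0)$. By (H2) and Lemma 3.2, its mean oscillation on $Q_r$ is $O(r^\beta+h^{15.5})$. Apply the partial Schauder estimate on cylinders of radius comparable to $\rho_\kappa$. For $r\gtrsim\sqrt{|t|}$ only this local estimate is needed. We obtain

$$\|J^{\rm host}\|_s\lesssim h^{15.5},\qquad\|J^{\rm host}\|_o\lesssim1. \tag{14}$$

For a probe, $\sigma(t)-\sigma(t_0)=O(|t-t_0|^{1/4})$ in the scaled $C^{1+\alpha}_x$ norm, by (11). Treat the resulting term as a force. Apply Lemma 3.2 with $\mathcal P=\operatorname{span}\{1,\Phi(\cdot,\kappa t_0)\}$ and $\epsilon=h^{7.5}$.

The coefficients $\mathfrak c_r$ of the approximations on $Q_r$ satisfy

$$|\mathfrak c_r-\mathfrak c_{2r}|\,r^\gamma\lesssim r^\beta+\epsilon.$$

Define $\mathfrak c(t_0)$ by projecting $w(\cdot,t_0)$ onto $\Phi(\cdot,\kappa t_0)$ in $L^2(B_{\sqrt\kappa})$. Summing the last inequality, and using $\gamma<\beta$, shows that this single coefficient works on all $Q_r$, with error $O(r^\beta+\kappa^{-\gamma}\epsilon)$.

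The same inequality shows that, as $\kappa\to0$, these functions $\mathfrak c$ approach the compact set of coefficients belonging to the limit problems with static frictions. Those coefficients are positive by (H3). We apply Lemma 7.2 to this compact set of pairs $(\phi,\mathfrak c)$, which does not depend on the relays or on $\kappa$. The coefficients $y_{il}$ are extended continuously, and b) holds on a neighbourhood.

Write $V^0$ for the solution of (12). Both $W^0$ and $V^0$ are evaluated at $(x,\kappa t)$. Since $\mathfrak c$ has degree $-\gamma$, the local estimates give

$$\|W-\kappa^{\gamma/2}W^0\|_s\lesssim h^{7.4}. \tag{15}$$

For the relays, (12) says that $(I+\Theta-C)V^0-DW^0$ is a gradient. Subtract the corresponding potential, frozen at $t_0$, from $v$. The difference solves a system with matrix close to $I$. Its force consists of the remainder of the probe flux, the time variation of $\Theta$, $\hat K$ and $F^{\rm r}$. Lemma 3.2 modulo constants applies. The drivers are treated in the same way. Therefore

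$$\|V-\kappa^{\gamma/2}V^0\|_s\lesssim h^{3.4},\qquad\Big\|U_i-\kappa^{\gamma/2}\sum_ly_{il}V_l^0\Big\|_s\lesssim h^{0.4}. \tag{16}$$

These arguments also bound $W,V,U$ in $\|\cdot\|_o$. All normalized concentrations are bounded, together with their scaled gradients in $C^\alpha_x$. They are therefore bounded multipliers for both norms.

**Step 3: the actual errors.** Let $\mathcal E$ assign to a point of $\mathcal S$ the error forces that really occur in (2) and (3). We claim that $\mathcal E(\mathcal S)\subset\mathcal X$.

Consider a link between species of amplitudes $\eta>\eta'$, counting the host as $\eta=1$. It has size $\eta'/\eta$. After the subtraction made in Step 1, it contributes the term displayed in (13), an error $O(\eta')$ for the smaller partner, and an error $O((\eta'/\eta)^2)$ for the larger one. Links between relays contribute $O(h^{12})$.

The link of a driver with its slow species contributes $O(h\kappa^{-\gamma/2})$ to the driver. Slow fluxes enter with a factor $\kappa$, and the terms containing $\delta_0$ are negligible. In $\|\cdot\|_o$, the four errors are thus

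$$O(h^{16}),\qquad O(h^8),\qquad O(h^4),\qquad O(h^{0.98}).$$

They satisfy the bounds defining $\mathcal X$.

In the equation of slow species $i$, the reaction of higher levels is $O(\nu)$. Its friction against non-slow species is $O(\kappa/\varepsilon_i)$. It remains to estimate the drag exerted by their fluxes.

The host contributes $O(h^{15.5}/h^{15})$, by (14). A probe and its twin are mirror images. They have the same links to the slow species and opposite leading terms, so these terms cancel exactly. The same holds for twin relays, by Lemma 7.2 a). By (15) and (16), the remainders contribute

$$O(h^{8+7.4-15})+O(h^{12+3.4-15}).$$

Finally, the driver exerts the force $\phi_i\kappa^{-\gamma/2}U_i$. By (16) and Lemma 7.2 b),

$$\|\kappa^{-\gamma/2}U_i-b_i^0-z_i\|_s\le C'\delta^2+o(1).$$

Hence the actual force $e$ has norm at most $C\delta^2+C\nu+o(1)$. This is less than $\delta$ for our order of choices, which proves the claim.

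**Step 4: conclusion.** The map $\mathcal E:\mathcal S\to\mathcal X$ is continuous. Along convergent sequences the concentrations converge uniformly and the fluxes weakly, and every error term is linear in the fluxes.

By Dugundji's theorem, extend $\mathcal E$ continuously to $\mathcal X\times\overline{\mathcal O}$, with values in $\mathcal X$. Couple the host equation with $X=\mathcal E$, and deform $\mathcal E$ linearly to a constant. No zero reaches $\partial\mathcal O$ during this homotopy. The fixed point index therefore equals the nonzero degree of the host.

At a fixed point, (2) holds exactly with the modification (3). All frictions and links are now constants. The links are nonnegative, and the concentrations are positive and of degree zero. Section 2.1 turns this into a solution of (1), with $c_0>0$ because $\delta_0$ is small. Parabolic regularity makes it smooth on $M$.

A slow species of level 1 is close to $2+\cos\theta$ at $t=0$. So the solution is not constant there, and Theorem 1.1 follows. ∎

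## 9. Bounded Surfaces

*Proof of Theorem 1.2.* Write (1) as $\partial_tc=\operatorname{div}(\mathfrak A(c)\nabla c)$. The no-flux condition is $\partial_\nu c=0$, and the entropy Hessian symmetrizes $\mathfrak A$ [3]. Let $\mathcal L$ be the linearization at the solution $c$ of Theorem 1.1.

**Step 1.** The operators $\rho^{2-\zeta}\mathcal L\rho^\zeta$ on $M$ form an analytic family of Fredholm operators of index zero. Up to conjugation, the family is periodic in $\operatorname{Im}\zeta$.

It is invertible for very negative real $\zeta$. Indeed, a kernel element gives a solution $v$ with $\|v(t)\|_{L^2}^2\sim|t|^{\zeta+1}$. Testing with the entropy Hessian bounds this growth by $|t|^{-C}$ for a fixed $C$.

By the analytic Fredholm theorem, there is $\gamma'\in(0,1)$ such that the family is invertible in a strip around $\operatorname{Re}\zeta=\gamma'$. Apply the Floquet transform [15] to data supported in one shell $\Lambda^j\le\rho\le\Lambda^{j+2}$. Shifting the contour gives a solution that decays geometrically relative to $\rho^{\gamma'}$, both inward and outward.

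Summing over the shells yields a bounded right inverse of $\mathcal L$. It acts from the scale-invariant parabolic $C^\alpha$ space with weight $\rho^{\gamma'-2}$ to the $C^{2+\alpha}$ space with weight $\rho^{\gamma'}$.

**Step 2.** After rescaling, $\Sigma$ contains a flat disc $B_6$. Let $c^{\rm out}$ be the smooth no-flux solution on $[-T,0]$ whose data agree with $c(-T)$ on $\{1\le r\le11/2\}$. Extend these data smoothly and positively, uniformly in $T$, so that they are constant near $\partial\Sigma$.

On $\{3/2\le r\le5\}$, all derivatives of $c$ and $c^{\rm out}$ agree at time $-T$. So their difference is $O(T)$ in $C^{2+\alpha}$ there. Glue them in $\{3<r<7/2\}$. The resulting function $\bar c$ solves (1) up to a residual $O(T)$ supported in this annulus.

The linearization at $\bar c$ has a right inverse in the weighted spaces, bounded uniformly for small $T$. We prescribe the boundary condition but no initial value. Given a right-hand side, first extend its part in $B_5$ to earlier times, apply Step 1, and cut off outside $B_{9/2}$. The remainder is $O(T)$ in $B_4$.

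Remove the outer part of this remainder by solving the linearized Neumann problem at $c^{\rm out}$ with zero initial data, and cut the result off inside $B_3$. The commutator contains at most first derivatives of a function with zero initial data, so it is $O(T^{1/2})$. A Neumann series gives the right inverse.

Since $\gamma'>0$, the nonlinear remainder is quadratic in these spaces. The contraction principle gives an exact no-flux solution $\bar c+v$ with $|v|\lesssim T\rho^{\gamma'}$. It is strictly positive, and smooth at time $-T/2$, which we take as the initial time. Because $v$ tends to zero at $(0,0)$, this solution has the same discontinuity there as $c$. ∎
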